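\documentclass{amsart}
\usepackage{amssymb}
\def\oo{\otimes}
\def\F{\mathbb F_p}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\bH{\mathbf H}\def\bL{\mathbf L}\def\bE{\mathbf E}
\def\et{{\text{et}}}\def\top{{\text{top}}}\def\st{{\text{st}}}
\def\Hom{\operatorname{Hom}}\def\RHom{\operatorname{RHom}}
\def\Ext{\operatorname{Ext}}\def\maps{\operatorname{map}}
\def\Spec{\operatorname{Spec}}\def\Spf{\operatorname{Spf}}
\def\LSym{\operatorname{LSym}}\def\Id{\operatorname{Id}}
\def\Poly{\operatorname{Poly}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

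\begin{document}
\title{Unstable operations in syntomic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all cohomology operations on the syntomic cohomology groups
$H^n_\et(-,\Z/p(i))$ over a field of characteristic $p$, for every $n$ and $i$.
They come from a free derived algebra on part of the Milnor basis. For $n\ge2i$
this says that they are polynomials in composites of Epstein's and Voevodsky's
operations. In particular, the syntomic Steenrod algebra contains every
bistable operation. For $n\ge2i$ the classification holds over every
quasisyntomic base, such as $\Z_p$.
\end{abstract}
\maketitle

Steenrod operations on the mod-$p$ motivic cohomology of varieties of
characteristic $p$ have been constructed in several recent papers
\cite{FrS,Prim,AE}. They also act on Milne's groups
\[
H^{n,i}(X)=H^n_\et(X,\Z/p(i))=H^{n-i}_\et(X,\Omega^i_{\log}),
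\]
known as \'etale motivic or syntomic cohomology. Carmeli and Feng \cite{CF}
used them there to finish the proof of Tate's conjecture that the Brauer group
of a surface over a finite field is symplectic. Here we find all operations on
these groups, stable or not. For a prime which is invertible in the ground
field, the \'etale operations were classified by Guillou and Weibel \cite{GW},
building on work of Breen and Jardine.

Let $k$ be a field of characteristic $p$. As in \cite{GW}, an \emph{operation}
on $H^{n,i}$ is a natural transformation $H^{n,i}\to H^{a,w}$ of set-valued
functors on smooth simplicial $k$-schemes, and the operations form a bigraded
ring under cup product. The functor $H^{n,i}$ is zero for $n<i$, and for $i=0$
it is represented by a constant simplicial set, so that Cartan's computation
applies. In all remaining cases, $n\ge i\ge1$, we prove in
Theorem \ref{main} that the ring of operations is
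\[
H^{*,*}(k)\oo\cC_{n,i},
\]
where $\cC_{n,i}$ is the explicit ring of Definition \ref{def:C} below.
Corollary \ref{bistable} shows that the syntomic Steenrod algebra of
\cite{AE,CF} is the algebra of all bistable operations; this point is expressly
left open in the introduction to \cite{CF}. Theorem \ref{mixed} extends the
classification, for $n\ge2i$, to $p$-adic formal schemes in mixed
characteristic.

The closest earlier result is the theorem of Bachmann and Hopkins \cite{BH},
who determine the motives of the spaces $K(\Z_{(p)}(i),2i)$ and the motivic
Steenrod algebra in characteristic $p$. Derived algebras govern their answer,
as they do ours. Their theorem belongs to $\mathbb A^1$-homotopy theory, whereas
syntomic cohomology is not $\mathbb A^1$-invariant, and we do not use it. The
shape of our generators for $n\ge2i$ is the one conjectured by Guillou and
Weibel for motivic cohomology away from the characteristic. Operations defined
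only on fields were studied by Vial \cite{Vial} and Totaro \cite{Totaro}.

When the prime is invertible, the \'etale Eilenberg-Mac\,Lane object is locally
constant, and this reduces the problem to topology. No such reduction is
available for $\Omega^i_{\log}$. Our plan is to compute the Hodge cohomology of
the Eilenberg-Mac\,Lane object, and to show that it is spanned by logarithmic
classes. Section \ref{sec:ops} explains why this suffices and recalls the two
known families of operations.

In Section \ref{sec:Ga} we prove a vanishing theorem in the spirit of Breen's
work \cite{Breen}: in the derived sense there are no natural maps from
$\Omega^a$ to $\cO$ when $a\ge2$, even after Frobenius twisting. The reason is
that such maps cannot distinguish the sheaf of rings $\cO$ from a polynomial
ring in one variable. This rests on the cohomology of strict polynomial
functors \cite{FLS,FS,Ch,Touze,DT}.

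In Section \ref{sec:circle} we convert maps into $\Omega^w$ to maps into $\cO$,
by multiplying the test scheme with the graded circle of \cite{MRT,Raksit}.
This is a form of the transmutation of Drinfeld and Bhatt--Lurie; see
\cite{Bhatt}. The Milnor monomials then appear as the Hodge cohomology of the
circle, and the vanishing theorem removes all but those of length $i$. The
stable operations are found in Section \ref{sec:stable}, the unstable ones in
Section \ref{sec:unstable}, and mixed characteristic is treated in
Section \ref{sec:mixed}. Section \ref{sec:open} records what is left.

\medskip
We end the introduction by describing the ring $\cC_{n,i}$. We write $\LSym$
for the free derived commutative algebra functor, defined on all complexes
\cite[\S3]{BM}, \cite[\S4]{Raksit}. The \emph{Chow degree} of a class in
$H^{a,w}$ is $a-2w$.

\begin{defn}\label{def:C}
Give $\xi_j$ and $\tau_j$ weight $p^j$ in
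$\F[\xi_0,\xi_1,\dots]\oo\Lambda[\tau_0,\tau_1,\dots]$. Let $\Pi_i$ be the set
of monomials with exactly $i$ factors which are divisible by $\xi_0$ or
$\tau_0$. For $m\in\Pi_i$ let $w(m)$ be its weight and $e(m)$ the number of its
factors $\tau_j$. Put
\[
\cC_{n,i}=\bigotimes_{m\in\Pi_i}H^*\LSym(\F\cdot x_m),
\]
where $x_m$ has weight $w(m)$ and cohomological degree $c=n-2i+e(m)$. A class
of degree $c'$ and weight $w$ is given the bidegree $(c'+2w,w)$.

The factors are classical. If $c<0$ the factor is $H_*(K(\Z,-c),\F)$, computed
by Cartan \cite{Cartan}. It is a tensor product of exterior algebras and
algebras $\F[x]/x^p$, on generators of negative degree.

If $c\ge0$ it was computed by Priddy \cite{Priddy}. Call
$I=(\epsilon_1,s_1,\dots,\epsilon_h,s_h)$ \emph{admissible of length $h$} if
$\epsilon_j\in\{0,1\}$, $s_j\ge ps_{j+1}+\epsilon_{j+1}$ and $s_h\ge0$.
Trailing zeros count toward the length. Put
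$\cP^I=\beta^{\epsilon_1}\cP^{s_1}\cdots\beta^{\epsilon_h}\cP^{s_h}$, where
$\beta^\epsilon\cP^s$ raises the degree by $2s(p-1)+\epsilon$ and multiplies the
weight by $p$. The factor is the free graded-commutative algebra (polynomial if
$p=2$) on $x_m$ and those admissible
$\cP^Ix_m=\beta^{\epsilon_1}\cP^{s_1}y$ with $2s_1<\deg y$; for $p=2$ the
condition is $2s_1+\epsilon_1<\deg y$.
\end{defn}

The generator $x_m$ stands for the Milnor basis element dual to $m$, with
$\xi_0=1$. For instance $\Pi_1=\{\xi_0,\tau_0\}$, corresponding to the identity
and the Bockstein. So the operations on $H^{1,1}$ are the
$H^{*,*}(k)$-linear combinations of the $x^\epsilon\beta(x)^a$.

\section{Operations at the characteristic}\label{sec:ops}

Unless we say otherwise, presheaves are defined on smooth affine $\F$-schemes
and forms are taken over $\F$. The closed forms $Z^w$, the exact forms $B^w$ and
the Cartier operator $C$ fit into exact sequences
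\begin{equation}\label{cartier}
0\to Z^w\to\Omega^w\xrightarrow{d}B^{w+1}\to0,\qquad
0\to B^w\to Z^w\xrightarrow{C}\Omega^w\to0.
\end{equation}
The \'etale sheaf $\nu(w)=\Omega^w_{\log}$ is the kernel of the surjection
$1-C:Z^w\to\Omega^w$. We also write $\nu(w)$ for $R\Gamma_\et(-,\nu(w))$, which
on affine schemes is the fiber of $1-C$.

If $Y$ is a presheaf of spaces, $R\Gamma(Y,E)$ is the mapping spectrum
$\maps(\Sigma^\infty_+Y,E)$. If $Y$ is a presheaf of spectra, it is
$\maps(Y,E)$. Our coefficients $E$ are truncated \'etale sheaves, so $Y$ may be
replaced by its \'etale sheafification. For an $\F$-vector space $U$ we put
\[
\bL^w(Y)=R\Gamma(Y,\nu(w))[w],\qquad
\bH^w(Y;U)=R\Gamma(Y,\Omega^w\oo U)[w],
\]
and omit $U$ when it is $\F$. Thus the cohomology of $\bL^w$ is $H^{*,w}$,
indexed by Chow degree. A class of $\bH^w(Y)$ is \emph{logarithmic} if it comes
from $\bL^w(Y)$.

For a presheaf of spaces, $\bL(Y)\to\bH(Y)$ is a map of weight-graded
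$E_\infty$-algebras. The target is a graded derived algebra, because
$\bH(\Spec T)=\LSym_T(\Omega^1_T[1])$ and graded derived algebras are closed
under limits.

Let $K_r$ be the Eilenberg-Mac\,Lane sheaf $K(\nu(i),r)$. By Yoneda's lemma, as
in \cite[\S3]{GW}, the operations on $H^{r+i,i}$ over $k$ are the cohomology
classes of the corresponding sheaf over $k$. That sheaf is the base change of
$K_r$, since $k$ is a filtered colimit of smooth $\F$-algebras. So we must
compute $H^{*,*}(K_r\times\Spec k)$.

\begin{defn}
We say that classes $e_\alpha\in H^{c_\alpha}\bL^{w_\alpha}(Y)$ form a
\emph{Tate basis} of $Y$ if they induce an equivalence
$\bigoplus_{w_\alpha=w}U[-c_\alpha]\to\bH^w(Y;U)$ for all $w$ and $U$, and only
finitely many have a given degree and weight.
\end{defn}

\begin{lem}\label{LH}
If $\{e_\alpha\}$ is a Tate basis of $Y$, then $H^{*,*}(Y\times\Spec k)$ is the
free $H^{*,*}(k)$-module on the $e_\alpha$.
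\end{lem}

\begin{proof}
Multiplication by logarithmic forms commutes with the maps in \eqref{cartier}
and with $1-C$. For $E=\Omega$, $Z$, $B$ or $\nu$, the $e_\alpha$ therefore give
compatible maps
\[
\bigoplus\nolimits_\alpha E^{w-w_\alpha}(k)[-c_\alpha-w_\alpha]\to
R\Gamma(Y\times\Spec k,E^w).
\]
For $E=\Omega$ these are equivalences, since
$\Omega^w(T\oo k)=\bigoplus_a\Omega^a_T\oo\Omega^{w-a}_k$. Starting from
$B^0=0$, the sequences \eqref{cartier} give the same conclusion for $Z^0$,
$B^1$, $Z^1,\dots$ in turn. It follows for the fiber of $1-C$.
\end{proof}

\begin{ex}[Test classes]\label{test}
We regard $B\mu_p$ as the simplicial scheme of the action of $\mathbb G_m$ on
itself through the $p^{th}$ power. It carries classes $u\in H^{1,1}$ and
$v=\beta u\in H^{2,1}$, of Chow degrees $-1$ and $0$, and $v$ comes from
$B\mathbb G_m$. The Hodge cohomology rings of $B\mu_p$ and $B\mathbb G_m$ are
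$\Lambda[u]\oo\F[v]$ and $\F[v]$. Hence $(B\mu_p)^i\times(B\Z/p)^N$ has a Tate
basis made of the monomials in $u_1,v_1,\dots,u_i,v_i$ times a basis of
$H^*_\top((B\Z/p)^N)$, the latter lying in weight $0$. The \emph{test classes}
are
\[
x_ez=u_1\cdots u_e\,v_{e+1}\cdots v_i\cdot z,\qquad
0\le e\le i,\quad z\in H^*_\top((B\Z/p)^N).
\]
\end{ex}

We now recall the two families of operations. Annala and Elmanto
\cite[Theorem 1.1]{AE} construct endomorphisms $\beta$ and $P^a$ of the mod-$p$
motivic cohomology spectrum over $\F$. They have Voevodsky's bidegrees and
satisfy his Adem, Cartan and instability relations. By \cite{GL} they sheafify
to operations on $H^{*,*}$; see also \cite{CF}. The correction terms for $p=2$
in \cite{RPO} are multiples of classes of positive weight in the motivic
cohomology of the base, which vanish over $\mathbb F_2$.

For $m\in\Pi_i$ let $\theta_m$ be the element of the Milnor basis
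\cite{Milnor}, \cite[\S12]{RPO} dual to $m|_{\xi_0=1}$. It is a map of sheaves
of spectra
\[
\theta_m:\nu(i)[i]\to\nu(w(m))[w(m)+e(m)].
\]
All we need is its effect on test classes. Up to sign, $\theta_m(x_ez)$ is the
coefficient of $m|_{\xi_0=1}$ in the product obtained by substituting
\begin{equation}\label{coaction}
u\mapsto u+\sum_{j\ge0}\tau_jv^{p^j},\qquad
v\mapsto v+\sum_{j\ge1}\xi_jv^{p^j},\qquad z\mapsto z+\tau_0\beta z.
\end{equation}
(The operations $P^a$ with $a>0$ kill $z$ for reasons of weight.)

The second family consists of the Steenrod operations $\beta^\epsilon\cP^s$,
$s\in\Z$, of the $E_\infty$-algebras $\bL$ and $\bH$ \cite{May}. For $p=2$ the
symbol $\beta^\epsilon\cP^s$ means $Sq^{2s+\epsilon}$. They commute with
suspension and satisfy the Cartan formula, and $\beta^\epsilon\cP^s$ vanishes in
degrees less than $2s+\epsilon$. Because we index by Chow degree, on $H^{*,w}$
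our $\cP^s$ is a unit multiple of the operation of Epstein \cite{Epstein} which
is called $P^{s+w}$ in \cite{GW}.

\begin{lem}\label{Ptest}
Let $g$ be a polynomial over $\F$ in the $u_j$ and $v_j$, and let $\bar g$ be
the result of setting all $u_j=0$. Then
$\beta^\epsilon\cP^s(gz)=\bar g^{\,p}\cdot\beta^\epsilon P^s_\top(z)$ in $\bL$,
where $P_\top^s$ is the topological operation. In particular this is zero for
$s<0$.
\end{lem}

\begin{proof}
By the Cartan formula it suffices to treat $z$, $u$ and $v$. The case of $z$ is
clear. For $s\ge0$, instability shows that all the operations kill $u$ and $v$,
except that $\cP^0v=v^p$. For $s<0$ they kill $u$ and $v$ because
$\bL(B\mu_p)$ lies in degrees $\ge-1$ and $\bL(B\mathbb G_m)$ in degrees $\ge0$,
by Lemma \ref{LH}.
\end{proof}

The following result is the stable form of Priddy's computation
\cite{Priddy}; see also \cite{Breen}.

\begin{thm}[Priddy, Breen]\label{priddy}
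The complex $\lim_r\LSym^d(\F[-r])[r]$ is zero unless $d=p^h$. For $d=p^h$ we
call it $\cB_h$. Its cohomology has as a basis the $\cP^I$ with $I$ admissible
of length $h$. The limit is attained in each degree.
\end{thm}

\section{Maps to the additive group}\label{sec:Ga}

In this section and the next, $k$ is an algebraically closed field of
characteristic $p$ containing a transcendental element $t$. Presheaves are
functors on the category $\Poly$ of finitely generated polynomial $k$-algebras,
extended to all polynomial algebras by filtered colimits. Tensor products are
over $k$ unless marked. For a $k$-linear presheaf $M$ and $h\in\Z$, the twist
$M^{(h)}$ is the extension of scalars along $F^h:k\to k$. Thus the Cartier
operator is a $k$-linear map $Z^a\to(\Omega^a)^{(1)}$.

Let $M$ be a presheaf with values in $D(k)$. If the functor
$U\mapsto\RHom_k(M,\cO\oo U)$ on $D(k)$ is corepresentable, we write $\cH(M)$
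for the corepresenting complex and $\cH_*(M)$ for its homology. We call $M$
\emph{acyclic} if $\cH(M)=0$. The presheaves for which $\cH$ is defined are
closed under colimits and shifts, and $\cH$ preserves these.

\begin{lem}\label{kunneth}
If $\cH(M)$ and $\cH(N)$ are defined then $\cH(M\oo N)\simeq\cH(M)\oo\cH(N)$. If
$N$ is acyclic then so is $M\oo N$, for any $M$. Hence every module over an
acyclic presheaf of rings is acyclic.
\end{lem}

\begin{proof}
The value at $T$ of the internal Hom from $N$ to $\cO\oo U$ is
$\RHom(N,\cO\oo T\oo U)=\RHom(\cH(N),T\oo U)$. So in
$\RHom(M\oo N,\cO\oo U)$ we may replace $N$ by the constant presheaf $\cH(N)$.
For the last statement, an $N$-module $M$ is a retract of $M\oo N$.
\end{proof}

By a \emph{polynomial functor} we mean a direct sum of homogeneous strict
polynomial functors over $k$ \cite{FS}. They are closed under composition. We
write $S=\bigoplus S^d$ for the symmetric algebra functor. Ext groups of
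polynomial functors will be taken in the category of all functors from
finite-dimensional vector spaces to vector spaces.

\begin{thm}\label{functor}
Let $\Phi$ be a strict polynomial functor of degree $d$.
\begin{enumerate}
\item $\Ext^q(\Phi,S^d)=0$ for odd $q$.
\item $\Ext^q(\Id,\Id)=k$ for even $q\ge0$.
\item $\Ext^*(\Id^{(1)},\Id^{(1)})\to\Ext^*(\Id^{(1)},S^p)$ is onto.
\end{enumerate}
\end{thm}

\begin{proof}
Since $k$ is infinite and perfect, \cite[Theorem 1]{DT} identifies these groups
with the Ext groups of strict polynomial functors after sufficiently many
Frobenius twists. For those, (1) is proved in \cite{Ch} and \cite[\S4]{Touze},
and (2) and (3) in \cite[\S4]{FS}, following \cite{FLS}.
\end{proof}

\begin{lem}\label{even}
For every polynomial functor $\Phi$, $\cH(\Phi(\cO))$ is defined and its
homology lies in even degrees $\ge0$. The presheaf $\cO^{(h)}$ is acyclic for
$h<0$.
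\end{lem}

\begin{proof}
The left Kan extension of $\Phi$ along $V\mapsto S(V)$ is $T\mapsto\Phi(T)$. So
\[
\RHom(\Phi(\cO),\cO\oo U)=\RHom\Bigl(\Phi,\bigoplus\nolimits_eS^e\oo U\Bigr).
\]
Suppose $\Phi$ has degree $d$. Multiplication by $t$ is a natural endomorphism
of every vector space. It acts on $\Phi$ by $t^d$ and on $S^e$ by $t^e$, and
these two actions agree on Ext groups. Since $t^d-t^e\ne0$ for $e\ne d$, only
$S^d\oo U$ contributes. The functor $U\mapsto S^d\oo U$ preserves limits, so
$\cH(\Phi(\cO))$ exists, and its homology is dual to $\Ext^*(\Phi,S^d)$. Now
apply Theorem \ref{functor}(1). For $\Id^{(h)}$ with $h<0$, the same argument
applies with $d=p^h$, and no $S^e$ contributes.
\end{proof}

\begin{lem}\label{commute}
Let $M=\Phi(\cO)$ and let $\Psi$ be a polynomial functor. There is an
isomorphism $\cH_*(\Psi(M))\cong\Psi(\cH_*M)$. It is natural in $\Psi$, and for
arbitrary $k$-linear maps between such presheaves $M$.
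\end{lem}

\begin{proof}
Both sides are exact in $\Psi$, the left side because it lies in even degrees
by Lemma \ref{even}. For the $d$-fold tensor power, Lemma \ref{kunneth} gives a
$\Sigma_d$-equivariant isomorphism. Passing to coinvariants gives one for each
tensor product $S^\lambda$ of symmetric powers. The tensor power is projective
among strict polynomial functors, with endomorphism ring $k[\Sigma_d]$. So every
map $S^\lambda\to S^\mu$ lifts to an element of $k[\Sigma_d]$ and is compatible
with these isomorphisms. Finally, the $S^\lambda$ are injective and every
strict polynomial functor is the kernel of a map between sums of them.
\end{proof}

The next statement is a version of B\"okstedt periodicity.

\begin{lem}
The graded algebra $E=\cH_*(\cO)$ is a polynomial ring $k[\sigma]$, with
$\sigma$ in degree $2$.
\end{lem}

\begin{proof}
By Theorem \ref{functor}(2), $E$ has dimension one in each even degree, so it
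suffices to show that the $p^{th}$ power map $E^{(1)}\to E$ is injective. By
Lemma \ref{commute}, this map is induced by the Frobenius $F:\cO^{(1)}\to\cO$.
Its dual sends $x\in\Ext^*(\cO,\cO)$ to $x\circ F$. The relative Frobenius is a
natural transformation from the autoequivalence $T\mapsto T^{(1)}$ of $\Poly$ to
the identity. Hence $x\circ F=F\circ x'$, where $x\mapsto x'$ is the bijection
$\Ext^*(\cO,\cO)\to\Ext^*(\cO^{(1)},\cO^{(1)})$ given by this autoequivalence.
Composition with $F$ on the left is the surjection of
Theorem \ref{functor}(3).
\end{proof}

\begin{prop}\label{evaluate}
If $M$ is a twist $(\Omega^a)^{(h)}$, $(Z^a)^{(h)}$ or $(B^a)^{(h)}$ with
$h\ge0$, then $\cH_*(M)\cong M(k[\sigma])$. This is compatible with $d$ and with
the $\cO$-module structure of $\Omega^a$.
\end{prop}

\begin{proof}
Let $S^{\circ q}$ be the $q$-fold composite of $S$. The bar resolution
$S^{\circ(\bullet+1)}(T)\to T$ of a polynomial algebra has an extra degeneracy.
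So $M$ is the realization of the simplicial presheaf
$(M\circ S^{\circ(\bullet+1)})(\cO)$, and each $M\circ S^{\circ(q+1)}$ is a
polynomial functor. The degeneracies, and all faces but the last, come from maps
of polynomial functors. The last face is obtained by applying the polynomial
functor $M\circ S^{\circ q}$ to the linear map $S(\cO)\to\cO$. By
Lemma \ref{commute}, applying $\cH_*$ produces the simplicial vector space
$M(S^{\circ(\bullet+1)}E)$. As $E$ is a polynomial algebra, this is a resolution
of $M(E)$, and the spectral sequence of the realization collapses.
\end{proof}

\begin{thm}\label{vanishing}
For $a\ge2$ and all $h\in\Z$, the presheaves $(\Omega^a)^{(h)}$, $(Z^a)^{(h)}$
and $(B^a)^{(h)}$ are acyclic.
\end{thm}

\begin{proof}
For $h\ge0$ this follows from Proposition \ref{evaluate}, since $k[\sigma]$ has
no forms of degree $\ge2$. By Lemmas \ref{kunneth} and \ref{even}, the twist
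$M^{(h)}$ of an $\cO$-module is acyclic for $h<0$, and that of a module over
$\cO^p\cong\cO^{(1)}$ is acyclic for $h<-1$. Only $(Z^a)^{(-1)}$ and
$(B^a)^{(-1)}$ remain. By \eqref{cartier} and induction on $a$, it suffices to
prove that $(Z^1)^{(-1)}$ is acyclic.

The exact sequence of $\cO$-modules
\[
0\to\cO\to\cO^{(-1)}\to(Z^1)^{(-1)}\to\Omega^1\to0
\]
defines a map $\kappa:\Omega^1\to\cO[2]$, and we must show that $\cH(\kappa)$ is
an equivalence. It induces a $k[\sigma]$-linear map
$k[\sigma]\,d\sigma\to k[\sigma]$, so it suffices to see that $d\sigma$ has
nonzero image. This is the statement that $\kappa\circ d$ is nonzero in
$\Ext^2(\cO,\cO)$. After one twist, that class is represented in
$\Ext^2(\Id^{(1)},\Id^{(1)})$ by the part of polynomial degree $p$,
\[
0\to\Id^{(1)}\to S^p\to Z^1_p\to\Id^{(1)}\to0.
\]
The last map has no section. Indeed, by naturality from dimension one a section
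would send $y$ to $y^{p-1}dy$, which is not additive. So we have a nonzero class
in $\Ext^1(\Id^{(1)},S^p/\Id^{(1)})$. Its image in $\Ext^2$ is nonzero because
$\Ext^1(\Id^{(1)},S^p)=0$.
\end{proof}

Since $\nu(i)$ is not $k$-linear, we need to pass from linear maps to maps of
spectra. We do this one weight at a time. Fix $w\ge1$. If $M$ is a presheaf of
spectra with an action of the discrete group $k^\times$, and $U$ is a vector
space, put
\[
\bE_w(M;U)=\RHom_k\bigl((k\oo_{\mathbb S}M)_{hk^\times},\ \cO\oo U\bigr),
\]
where $\lambda\in k^\times$ acts on the factor $k$ by $\lambda^{-w}$. This is the
derived space of maps $f:M\to\cO\oo U$ with $f(\lambda x)=\lambda^wf(x)$.

The group $k^\times$ is uniquely $p$-divisible, so $H_*(k^\times,k)=k$; also
$t^w\ne t^e$ for $e\ne w$. It follows that if $X$ is an affine space with a
linear action of $\mathbb G_m$, then $\bE_w(\Sigma^\infty_+X;U)=\cO(X)_w\oo U$,
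where $\cO(X)_w$ is the space of functions of weight $w$.

For a presheaf $M$ of $k$-vector spaces and $l\ge0$, let $M\{l\}$ denote $M$
with $\lambda$ acting as the scalar $\lambda^l$.

\begin{lem}\label{weights}
(1) We have $\bE_w(M\{l\};U)=0$ unless $w=p^hl$ for some $h\in\Z$ such that
$M^{(h)}$ is not acyclic.

(2) If $w=p^hl$ with $h\ge0$, then $\bE_w(\cO\{l\};U)\simeq\cB_h\oo_{\F}U$.
\end{lem}

\begin{proof}
(1) The Postnikov tower of $k\oo_{\mathbb S}\F$ filters $k\oo_{\mathbb S}M$ by
sums of nonnegative shifts of $k\oo_{\F}M$, of increasing connectivity. So we may
replace $k\oo_{\mathbb S}M$ by $k\oo_{\F}M$. Its homotopy orbits are $R\oo_kM$,
where
\[
R=k\oo^L_{k[k^\times]}(k\oo_{\F}k),\qquad
[\lambda]\mapsto\lambda^{-w}\oo\lambda^l.
\]
The three rings here are perfect, so $R$ is discrete and perfect
\cite[Lemma 3.16]{BS}. In particular it is reduced.

A point of $R$ is a pair of embeddings $s_1,s_2$ of $k$ in a field, with
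$s_2(\lambda)^l=s_1(\lambda)^w$ for all $\lambda$. This forces $l>0$. As $k$ is
algebraically closed, $s_2=s_1g$ for an endomorphism $g$ of $k$, and
$g(\lambda)^l=\lambda^w$. Write $l=p^al'$ and $w=p^bw'$ with $l',w'$ prime to
$p$, and put $g'=F^{a-b}g$. Then $g'(\lambda)^{l'}=\lambda^{w'}$, and comparing
kernels gives $l'=w'$. Now $g'(\lambda)/\lambda$ is a homomorphism from a
divisible group to a finite one, so $g'$ is the identity. Thus $R=0$ unless
$w=p^hl$, in which case $R=k$ and $R\oo_kM=M^{(h)}$.

(2) As a presheaf of spectra, $\cO$ is the colimit of the
$\Sigma^{-r}\Sigma^\infty K(\mathbb G_a,r)$. Here $K(\mathbb G_a,r)$ is a
simplicial affine space whose functions compute $\LSym(k[-r])$, and $\LSym^d$
has weight $dl$. Apply Theorem \ref{priddy}.
\end{proof}

\section{The graded circle}\label{sec:circle}

Let $W$ be the group scheme of $p$-typical Witt vectors over $k$, acting on
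itself by $x\cdot y=y+Fx$. Let $\Spec A^q=W\times W^q$ be the simplicial scheme
of this action. We write $x_0,x_1,\dots$ for the Witt coordinates of $x$ and
$y_1,y_2,\dots$ for those of $y$, and give $x_j$ and $y_j$ weight $p^j$. Then
$A^\bullet$ is a cosimplicial graded polynomial algebra, finite-dimensional in
each weight. Normalized $q$-cochains of $A^\bullet$, or of its de Rham complex,
have weight at least $q$.

The quotient stack is the graded circle $BW[F]$, where $W[F]$ is the kernel of
Frobenius. The group $W[F]$ is the divided power hull of the origin in
$\mathbb G_a$ \cite[3.2.6]{Drinfeld}, so its graded distribution algebra is a
polynomial ring in one variable. Hence
\begin{equation}\label{circle}
H^*(A^\bullet)=H^*(W[F],k)=k\oplus k\cdot x_0,\qquad x_0\in A^1.
\end{equation}
We let $\lambda\in k^\times$ act on the weight $l$ part of $A^\bullet$ by
$\lambda^l$.

\begin{prop}\label{transmute}
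For every presheaf of spectra $M$ and every $w\ge1$,
\[
\maps(M,\Omega^w[w]\oo U)\simeq\bigl|\bE_w(M(-\oo A^\bullet);U)\bigr|.
\]
\end{prop}

\begin{proof}
Let $A$ be a connected graded algebra, finite-dimensional in each weight. For
$R\in\Poly$ let $J(R,A)$ be the space of functions of weight $w$ on the
ind-affine space $T\mapsto\Hom(R,T\oo A)$. If $R=S(V)$, it is the weight $w$
part of $S(V\oo A^\vee)$, where $A^\vee$ is the graded dual. We have
\[
\bE_w(M(-\oo A^q);U)\simeq\maps(M,J(-,A^q)\oo U),
\]
because both sides take colimits in $M$ to limits and they agree when
$M=\Sigma^\infty_+\Spec R$.

The simplicial vector space $(A^\bullet_l)^\vee$ is $l$-skeletal, so
$J(R,A^\bullet)$ is $w$-skeletal. Its realization is thus a finite colimit and
commutes with $\maps(M,-)$. By \eqref{circle}, the algebra map
$A^\bullet\to A^\bullet/A^\bullet_{\ge2}=k\oplus A_1^\bullet$ is a homotopy
equivalence of cosimplicial graded vector spaces. It therefore induces an
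equivalence on $J(R,-)$. Finally
$J(R,k\oplus A_1^\bullet)=S^w_R(\Omega^1_R\oo(A_1^\bullet)^\vee)$, and
$(A_1^\bullet)^\vee$ is a model of $k[1]$. Its realization is
$\LSym^w_R(\Omega^1_R[1])=\Omega^w_R[w]$, naturally in $R$.
\end{proof}

To apply this to $M=\nu(i)$ we need a small model of the de Rham complex of
$A^\bullet$. Let $D$ be the bicomplex of normalized cochains of
$\Omega^*_{A^\bullet}$, with de Rham differential $d$, cochain differential
$\delta$, and the Alexander-Whitney product. The forms
\[
\omega_j(x)=\sum\nolimits_{s\le j}x_s^{p^{j-s}-1}dx_s
\]
are the reductions of $p^{-j}$ times the differentials of the ghost components.
They are closed, they are a basis of the invariant forms on $W$, and
$C\omega_{j+1}=\omega_j$. Put
\[
a_j=\omega_j(x)\in\Omega^1_{A^1},\qquad b_0=x_0\in A^1,\qquad
b_{j+1}=\omega_j(y)\in\Omega^1_{A^0}\qquad(j\ge0).
\]
These are $\delta$-cocycles, and $a_j$ and $b_j$ have weight $p^j$. Moreover
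\[
db_0=a_0,\qquad dy_1=b_1,\qquad\delta y_1=\pm x_0^p,\qquad C(x_0^p)=b_0.
\]

\begin{lem}\label{hodgecircle}
The monomials in $k[a_0,a_1,\dots]\oo\Lambda[b_0,b_1,\dots]$ are a basis of the
$\delta$-cohomology of $D$.
\end{lem}

\begin{proof}
Since $\Spec A^\bullet$ is a simplicial group scheme,
$\Omega^*_{A^\bullet}=A^\bullet\oo\Lambda^*(N^\bullet)$, where $N^\bullet$ is the
cosimplicial space of invariant $1$-forms. Frobenius kills $1$-forms. So
$N^\bullet$ is the sum of constant lines spanned by the $b_j$, $j\ge1$, and
Dold-Kan models of $k[-1]$ generated by the $a_j$. The exterior algebra on a
summand of the first kind is $\Lambda[b_j]$. For one of the second kind, the
normalized cochains of $\Lambda^q$ are spanned by $a_j^q$. Now use
\eqref{circle} and the Eilenberg-Zilber theorem.
\end{proof}

Consider the following sub-bicomplexes of $D$:
\[
\cM_0=\langle b_0,a_0\rangle,\qquad
\cM_1=\langle y_1,b_1,x_0^p,a_1\rangle,\qquad
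\cM_r=\langle b_r,a_r\rangle\quad(r\ge2).
\]
Let $\mu$ run over the monomials in the $a_j$ $(j\ge0)$ and $b_j$ $(j\ge1)$, with
the factors in a fixed order, and let $\mu^{[r]}$ be $\mu$ with every index
raised by $r$. Each $\mu^{[r]}$ is killed by $d$ and $\delta$, and
$C\mu^{[r+1]}=\mu^{[r]}$. Multiplication defines a map of bicomplexes
\[
\cM=k\oplus\bigoplus\nolimits_{\mu,r}\cM_r\cdot\mu^{[r]}\longrightarrow D.
\]
The Cartier operator lifts to a map $C:H_d(\cM)\to\cM$ which lowers $r$ by one.
It is a $\delta$-quasi-isomorphism, because $H_d(\cM_0)=0$ and
$H_d(\cM_{r+1})$ maps isomorphically onto $\langle b_r,a_r\rangle$.

\begin{lem}\label{model}
For $T\in\Poly$, the map $\Omega^*_T\oo\cM\to\Omega^*_T\oo D$ is a
$\delta$-quasi-isomorphism on forms of each degree, and on closed forms of each
degree. It commutes with $C$.
\end{lem}

\begin{proof}
Up to order, each monomial $\ne1$ in Lemma \ref{hodgecircle} is uniquely
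$b_r\mu^{[r]}$ or $a_r\mu^{[r]}$, where $r$ is its least index. So $\cM\to D$ is
a $\delta$-quasi-isomorphism. By the Cartier isomorphism, so is
$H_d(\cM)\to H_d(D)$. Both statements survive tensoring with $\Omega_T^*$, by
the K\"unneth formula. The statement for closed forms follows by induction on
the degree, as in Lemma \ref{LH}.
\end{proof}

We can now bound the stable maps from $\nu(i)$ to Hodge cohomology. The
statement is over $\F$, in the notation of Section \ref{sec:ops}.

\begin{thm}\label{bound}
Let $i,w\ge1$. Then $\bH^w(\nu(i);U)\simeq\bH^w(\nu(i))\oo U$ for every
$\F$-vector space $U$. In each degree, the cohomology of $\bH^w(\nu(i))$ has
dimension at most that of
\[
\bigoplus\cB_h[i-e(m)],
\]
the sum being over $m\in\Pi_i$ and $h\ge0$ with $p^hw(m)=w$.
\end{thm}

\begin{proof}
On smooth algebras over a perfect field, $\Omega^j$ is left Kan extended from
polynomial $\F$-algebras. By \eqref{cartier}, so are $Z^j$ and $\nu(i)$. Hence
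for a $k$-vector space $U$ we may compute $\bH^w(\nu(i);U)$ on $\Poly$. We will
give it a finite filtration, natural in $U$, whose graded pieces are the
$\cB_h[i-e(m)]\oo_{\F}U$. This suffices, since every $\F$-vector space $U$ is
naturally a retract of $U\oo_{\F}k$.

We use Proposition \ref{transmute}. The complex $\nu(i)(T\oo A^q)$ is the fiber
of
\[
1-C:\bigoplus\nolimits_lZ^i(T\oo A^q)_l\to\bigoplus\nolimits_l\Omega^i(T\oo A^q)_l,
\]
where $l$ is the weight in $A^q$. The map $C$ divides weights by $p$, so the
terms with $l\le pw$ form a subcomplex. The terms with $l>pw$ are
$\cO^p$-modules in the variable $T$, and $w=p^hl$ would force $h<-1$. So
$\bE_w$ kills them, by Lemma \ref{weights}(1). The subcomplex has bounded
normalization, so $\bH^w(\nu(i);U)$ is $\bE_w$ of its total complex. By
Lemma \ref{model} we may replace $D$ by $\cM$ in this total complex. The summand
$k$ of $\cM$ has weight $0$ and contributes nothing.

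What remains is a finite sum over $\mu$. Fix $\mu$, with $i-s$ factors of which
$\alpha$ are $a_j$'s, and let $l$ be one more than its weight. Write $Y^s_r$,
$Z^s_r$ and $B^s_r$ for the $\delta$-complexes of all, closed and exact forms of
degree $s$ in $\Omega^*_T\oo\cM_r$, now given the weight $p^rl$. The summand of
$\mu$ is $G[-\alpha]$, where $G$ is the fiber of
\[
1-C:\bigoplus\nolimits_{r\le\rho}Z^s_r\to\bigoplus\nolimits_{r\le\rho}Y^s_r
\]
and $\rho$ is the largest integer with $p^\rho l\le pw$. From the definition of
$\cM_r$ we find
\begin{equation}\label{Bs}
B^s_0\simeq\Omega^{s-1}[-1],\quad
B^s_1\simeq Z^{s-1}\oplus B^{s-1}[-1],\quad
B^s_r\simeq B^{s-1}\oplus B^{s-1}[-1]\ \ (r\ge2).
\end{equation}
Here the term $Z^{s-1}$ arises as the kernel of the surjection
$\Omega^{s-1}\to B^s$ given by $\delta(d(\omega y_1))=\pm d\omega\cdot x_0^p$.

Suppose that $s\ge2$. Filter $G$ by $r$. The graded pieces are the fibers
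$B^{s+1}_r[-1]$ of the inclusions $Z^s_r\to Y^s_r$. By \eqref{Bs} they are built
from $\Omega^s$, $Z^s$ and $B^s$, so $\bE_w(G;U)=0$ by Theorem \ref{vanishing}
and Lemma \ref{weights}(1).

Suppose that $s\le1$. Now filter $G$ by the subcomplexes consisting of the
$Z^s_r$ with $r\ge r_0$ and the $Y^s_r$ with $r\ge r_0-1$. One graded piece is
$Y^s_\rho[-1]$. It is a complex of $\cO$-modules of weight $p^\rho l>w$, so
$\bE_w$ kills it. The others are the fibers of $C:Z^s_r\to Y^s_{r-1}$ (with
$Y^s_{-1}=0$), which are equivalent to the $B^s_r$. These vanish if $s\le0$. If
$s=1$, the only nonzero ones are
\[
B^1_0\simeq\cO\{l\}[-1]\qquad\text{and}\qquad B^1_1\simeq\cO^p\{pl\}\cong\cO\{l\}.
\]
By Lemma \ref{weights} they contribute only when $w=p^hl$ with $h\ge0$. In that
case $\rho\ge1$, and we obtain $\cB_h[\alpha+1]\oo U$ and $\cB_h[\alpha]\oo U$.

So only the $\mu$ with $i-1$ factors matter. Rename $a_j,b_j$ as $\xi_j,\tau_j$.
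The two contributions are then those of $m=\xi_0\mu$ and $m=\tau_0\mu$, and
each $m\in\Pi_i$ arises exactly once in this way.
\end{proof}

\section{Stable operations}\label{sec:stable}

We return to presheaves over $\F$.

\begin{thm}\label{stable}
Let $i\ge1$. The maps $\cP^I\theta_m$, with $m\in\Pi_i$ and $I$ admissible, form
a Tate basis of the sheaf of spectra $\nu(i)$. A nonzero class in $\bH(\nu(i))$
is nonzero on some test class.
\end{thm}

\begin{proof}
We first show that the $\cP^I\theta_m$ are linearly independent on test classes,
working in Hodge cohomology modulo the $u_j$. By \eqref{coaction},
$\theta_m(x_e)\equiv0$ unless $e=e(m)$. If
$m=\tau_{j_1}\cdots\tau_{j_e}\xi_{j_{e+1}}\cdots\xi_{j_i}$, then $\theta_m(x_e)$
is congruent to a polynomial $f_m$. It is a sum, with coefficients $\pm1$, of
the distinct monomials obtained from $v_1^{p^{j_1}}\cdots v_i^{p^{j_i}}$ by
permuting the first $e$ and the last $i-e$ variables. Since $\min j_a=0$, the
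polynomials $f_m^{p^h}$ with $e(m)=e$ and $h\ge0$ have no monomials in common.

Suppose that $\sum c_{m,I}\cP^I\theta_m$ kills all test classes, and let $e$ be
the largest $e(m)$ occurring with a nonzero coefficient. In $\theta_m(x_ez)$, a
term involving $\beta z$ survives modulo the $u_j$ only if $e(m)=e+1$. So
Lemma \ref{Ptest} gives
\[
\sum_{e(m)=e}\ \sum_h\pm f_m^{p^h}
\sum_{I\text{ of length }h}c_{m,I}\,P^I_\top(z)=0
\]
for all $z$. Thus each inner sum is zero. Distinct $I$ of the same length give
distinct admissible monomials $P^I_\top$ in the topological Steenrod algebra,
and these act independently on the groups $H^*_\top((B\Z/p)^N)$. This is a
contradiction.

By Theorems \ref{priddy} and \ref{bound}, the $\cP^I\theta_m$ are therefore a
basis in every weight $w\ge1$, for all coefficients $U$.

It remains to show that $\bH^0(\nu(i);U)=0$. Write $E^q(-)$ for the cohomology
of $\maps(\nu(i),-\oo U)$, which is zero on discrete sheaves for $q<0$. For
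$w\ge1$, our logarithmic classes span a subspace of $E^q(Z^w)$ which is carried
isomorphically onto $E^q(\Omega^w)$ both by the inclusion and by $C$. By
\eqref{cartier}, the kernels of these two surjections are $E^{q-1}(B^{w+1})$ and
$E^q(B^w)$. They are complements of the same subspace, hence isomorphic. By
induction on $q$ they all vanish.

In particular $E^*(B^1)=0$, so the Frobenius of $\cO$ acts bijectively on
$E^*(\cO)$. But the absolute Frobenius is a natural endomorphism of the identity
functor on $\F$-schemes. So its action through $\cO$ equals its action through
$\nu(i)$, and on $\nu(i)$ it is zero. Hence $E^*(\cO)=0$.
\end{proof}

A \emph{stable} operation on $H^{*,i}$ is a family of operations commuting with
simplicial suspension. It is the same as a cohomology class of the spectrum
$\nu(i)$, because the connectivity of $\Sigma^{-r}\Sigma^\infty K_r\to\nu(i)$
tends to infinity. A \emph{bistable} operation is a family of stable operations,
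one for each $i$, commuting with multiplication by
$c_1(\cO(1))\in H^{2,1}(\mathbb P^1)$.

\begin{cor}\label{bistable}
Let $k$ be a field of characteristic $p$. The stable operations on $H^{*,i}$,
$i\ge1$, form the free $H^{*,*}(k)$-module on the $\cP^I\theta_m$. The bistable
operations form the free $H^{*,*}(k)$-module on the Milnor basis, so they are
exactly the syntomic Steenrod algebra.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{stable} and Lemma \ref{LH}. Let
$\phi$ be bistable, raising weights by $b$, and take $i>\max(b,0)+1$. If $I$ is
not empty, $\cP^I\theta_m$ has weight at least $pi>i+b$. The $\theta_m$ with
$w(m)\le i+b$ are all the Milnor basis elements which raise weights by at most
$b$, since these have at most $b+1$ factors. So on $H^{*,i}$, $\phi$ is a unique
linear combination of Milnor basis elements. By the projective bundle formula,
two bistable operations which agree in weight $i$ agree in all lower weights.
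The combination is therefore independent of $i$.
\end{proof}

The following consequence is also contained in the comparison of the two
families of operations in \cite{CF}.

\begin{cor}\label{negative}
For $s<0$, the stable operation $\beta^\epsilon\cP^s$ is zero on $H^{*,i}$.
\end{cor}

\begin{proof}
We have $H^{*,*}(\F)=\Lambda[\eta]$ with $\eta\in H^{1,0}$. By Lemma \ref{LH},
the syntomic cohomology of $\nu(i)$ and of the test objects is free over
$\Lambda[\eta]$, and modulo $\eta$ it is their Hodge cohomology. Evaluation on
test classes is injective modulo $\eta$ by Theorem \ref{stable}, so it is
injective. Now apply Lemma \ref{Ptest}.
\end{proof}

\section{Unstable operations}\label{sec:unstable}

We pass from the spectrum $\nu(i)$ to the spaces $K_r$ by the bar construction,
one weight at a time.

\begin{lem}\label{weight0}
For all $r\ge0$ and all $U$, $\tilde H^*(K_r,\cO\oo U)=0$.
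\end{lem}

\begin{proof}
Otherwise there is a least $q\ge0$ such that
$\tilde H^{q+r}(K_r,\cO\oo U)\ne0$ for some $r$ and $U$. For any $r$, consider
the bar spectral sequence
\[
E_1^{s,j}=\tilde H^j(K_r^{\wedge s},\cO\oo U)\ \Rightarrow\
\tilde H^{s+j}(K_{r+1},\cO\oo U),\qquad s\ge1.
\]
The term $E_1^{s,*}$ is the reduced cohomology of $K_r^{\wedge(s-1)}$ with
coefficients in the sheaf of spectra
$T\mapsto\widetilde{R\Gamma}(K_r,\cO\oo T\oo U)$, which lies in degrees
$\ge q+r$. So $E_1^{s,j}=0$ for $j<q+r$, and $E_1^{2,q+r}$ is the group of pointed
maps from $K_r$ to the sheaf $T\mapsto\tilde H^{q+r}(K_r,\cO\oo T\oo U)$.

Frobenius acts injectively on this sheaf, because $F:T\to T$ is a split
injection of vector spaces. It is the constant map on $\pi_0K_r$. Hence
$E_1^{2,q+r}=0$, and $\tilde H^{q+r+1}(K_{r+1})\cong\tilde H^{q+r}(K_r)$ for all
$r$. This gives a nonzero class in $\bH^0(\nu(i);U)$, contrary to
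Theorem \ref{stable}.
\end{proof}

Let $V$ be the graded complex $\bigoplus_{m\in\Pi_i}\F[i-e(m)]$, with the summand
of $m$ in weight $w(m)$. The $\theta_m$ define a map $V\to\bH(\nu(i))$. For a
finite wedge of spheres $Q$, put $K(Q)=\Omega^\infty(\nu(i)\oo Q)$, so that
$K(S^r)=K_r$. Writing $V^Q$ for the reduced cochains of $Q$ with values in $V$,
we obtain a natural map of graded derived algebras
\[
\phi_Q:\LSym(V^Q)\to\bH(K(Q)).
\]
The source is a perfect complex in each weight.

\begin{thm}\label{hodge}
For all $Q$ and $U$, the map $\LSym(V^Q)\oo U\to\bH(K(Q);U)$ is an equivalence.
In particular, the Hodge cohomology ring of $K_{n-i}$ is $\cC_{n,i}$.
\end{thm}

\begin{proof}
We use induction on the weight $w$, the case $w=0$ being Lemma \ref{weight0}.
Let $\Gamma(Q)$ be the cofiber in weight $w$.

We have $K(Q\vee Q')=K(Q)\times K(Q')$, and on a product $\Omega^w$ is the sum of
the $\Omega^a\boxtimes\Omega^b$ with $a+b=w$. If $b<w$, then by induction
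$\bH^b(K(Q'))$ is perfect and commutes with coefficients. So the corresponding
summand of $\bH^w(K(Q\vee Q');U)$ is $\bH^a(K(Q);U)\oo\bH^b(K(Q'))$. The same
holds with the roles reversed if $a<w$. Comparing with
$\LSym(V^Q)\oo\LSym(V^{Q'})$ gives
$\Gamma(Q\vee Q')=\Gamma(Q)\oplus\Gamma(Q')$.

The suspension $\Sigma Q$ is the realization of the bar construction
$Q^{\vee\bullet}$. Both sides of $\phi$ turn this realization into a
totalization; for the source this is because $\LSym^d$ preserves finite
totalizations \cite[\S3]{BM}. Since $\Gamma$ takes wedges to sums, we get
$\Gamma(\Sigma Q)[1]\simeq\Gamma(Q)$.

Therefore $\Gamma(S^0)\simeq\lim_r\Gamma(S^r)[r]$. By Theorem \ref{priddy}, this
limit is the cofiber of the map
\[
\bigoplus\nolimits_{p^hw(m)=w}\cB_h[i-e(m)]\oo U\to\bH^w(\nu(i);U)
\]
given by the classes $\cP^I\theta_m$. It is zero by Theorem \ref{stable}. So
$\Gamma(Q)=0$ for all $Q$.
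\end{proof}

If $n\ge2i$, the ring $\cC_{n,i}$ is generated by the classes $\cP^I\theta_m$,
which are logarithmic. If $n<2i$ it also contains divided powers and their
higher analogues, and we need to know that these are logarithmic as well.

\begin{lem}\label{log}
Let $Y$ be a presheaf of spaces and $N$ a graded complex in positive weights.
If a map $N\to\bH(Y)$ has logarithmic image in cohomology, then so does the
induced map $\LSym(N)\to\bH(Y)$.
\end{lem}

\begin{proof}
Logarithmic classes form a subring. If $d$ is not a power of $p$, some
multiplication $\LSym^a\oo\LSym^{d-a}\to\LSym^d$ with $0<a<d$ is split onto, by a
transfer argument. So is $\LSym^p\LSym^{p^h}\to\LSym^{p^{h+1}}$. By induction it
suffices to treat $\LSym^p(N)$. As $N$ is a sum of shifts of $\F$, we may assume
that it is spanned by one logarithmic class. By naturality, we may assume that
this is the tautological class of $Y=K_r$, for some $i\ge1$ and $r\ge0$.

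Put $N(Q)=\F[i]^Q$. The tautological class gives a map $N(Q)\to\bL^i(K(Q))$, and
hence a natural map of cofiber sequences
\[
\begin{array}{ccccc}
N(Q)^{\oo p}_{h\Sigma_p}&\to&\LSym^pN(Q)&\to&\Theta(Q)\\
\downarrow&&\downarrow&&\downarrow\\
\bL^{pi}(K(Q))&\to&\bH^{pi}(K(Q))&\to&\Xi(Q).
\end{array}
\]
It suffices to prove that $\Theta(S^r)\to\Xi(S^r)$ is zero on cohomology. The
first two functors in the top row have the same cross effects and preserve
finite totalizations. As in the proof of Theorem \ref{hodge}, it follows that
$\Theta(\Sigma Q)[1]\simeq\Theta(Q)$. So it suffices to prove the claim after
applying $\lim_r(-)(S^r)[r]$, which we denote by a superscript $\st$.

By Theorem \ref{stable}, $\bL^\st\to\bH^\st$ is onto in cohomology, so
$\Xi^\st\to\bL^\st[1]$ is injective. The limit of the upper left term has as a
basis the operations $\beta^\epsilon\cP^s$ with $s\in\Z$. By
Theorem \ref{priddy}, the kernel of its map to $\cB_1[i]$ is spanned by those
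with $s<0$. This kernel is the image of the boundary map from $\Theta^\st$, and
it maps to zero in $\bL^\st$ by Corollary \ref{negative}.
\end{proof}

\begin{thm}\label{main}
Let $k$ be a field of characteristic $p$ and let $n\ge i\ge1$. The ring of all
cohomology operations on $H^n_\et(-,\Z/p(i))$ is isomorphic, as a bigraded
$H^{*,*}(k)$-algebra, to $H^{*,*}(k)\oo\cC_{n,i}$. The generator $x_m$
corresponds to $\theta_m$.

If $n\ge2i$, it is the free graded-commutative $H^{*,*}(k)$-algebra on the
operations $\cP^I\theta_m$ listed in Definition \ref{def:C}.
\end{thm}

\begin{proof}
By Theorem \ref{hodge} and Lemma \ref{log}, the Hodge cohomology ring
$\cC_{n,i}$ of $K_{n-i}$ consists of logarithmic classes. Lift its algebra
generators to $H^*\bL(K_{n-i})$, taking $\theta_m$ and $\cP^I\theta_m$ as the
lifts of $x_m$ and $\cP^Ix_m$. Apart from graded commutativity, the only
relations among the generators are $x^p=0$, for certain $x$ of negative degree
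(even if $p$ is odd). The $p^{th}$ power of such a lift is its image under an
operation $\beta^\epsilon\cP^s$ with $s<0$, so it is zero by
Corollary \ref{negative}.

We obtain a ring homomorphism $\cC_{n,i}\to H^*\bL(K_{n-i})$, which carries a
basis to a Tate basis by Theorem \ref{hodge}. The result follows from
Lemma \ref{LH}.
\end{proof}

\begin{ex}
Take $n=i$. A class of $\cC_{i,i}$ can have bidegree $(w,w)$ only if it comes
from $m=\xi_0^i$ and lies in the lowest degree of some $\LSym^d(\F[i])$. If
$i\ge2$, and $i$ is even or $p=2$, there is one such class for each $d$, the
divided power $H^{i,i}\to H^{di,di}$. Otherwise there are only $1$ and the
identity. This matches the operations on $K^M_i/p$ of fields found in
\cite{Vial,Totaro}.
\end{ex}

\section{Mixed characteristic}\label{sec:mixed}

In this section $H^{n,i}$ is the mod-$p$ syntomic cohomology of $p$-adic formal
schemes, defined by Bhatt, Morrow and Scholze \cite{BMS}. Operations over a
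quasisyntomic ring $R$ are natural transformations on smooth simplicial formal
$R$-schemes. We use two facts.

First, on $p$-complete animated rings, $\Z/p(i)$ lies in degrees $\le i+1$ and is
left Kan extended from completed polynomial $\Z_p$-algebras
\cite[Theorem 5.1]{AMMN}. On smooth $\F$-algebras it is $\nu(i)[-i]$
\cite[\S8]{BMS}. Call a presheaf $Y$ \emph{good} if it is a colimit of smooth
affine formal $\Z_p$-schemes, or of shifts of their suspension spectra, and write
$\bar Y$ for its restriction to $\F$. Then the spectrum $\Z/p(i)$ is good, and so
is the space $\Omega^\infty(\Z/p(i)[n])$ for $n>i$. Their restrictions to $\F$
are $\nu(i)[-i]$ and $K_{n-i}$.

Second, we use the description of $\Z_p(w)$ in \cite[\S\S6--7]{BMS}. It is a
quasisyntomic sheaf, zero for $w<0$, and is the fiber of
\[
\varphi_w-1:\cN^{\ge w}\widehat\Delta\{w\}\to\widehat\Delta\{w\},
\]
where $\widehat\Delta$ is prismatic cohomology completed for the Nygaard
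filtration $\cN^{\ge*}$. Fix a perfectoid quasisyntomic cover $R_0$ of $\Z_p$. For
a quasisyntomic $R_0$-algebra $T$, the graded ring $\cN^*\widehat\Delta_T$ is an
algebra over $R_0[\sigma]$, with $\sigma$ of weight $1$. Its quotient by $\sigma$
is the $p$-completion of $\bigoplus_jL\Omega^j_{T/R_0}[-j]$. The resulting map
from syntomic to Hodge cohomology is induced by the map from topological cyclic
homology to Hochschild homology. So it factors through $L\Omega^j_{T/\Z_p}$, and
over $\F$ it is the inclusion of $\nu(j)$ in $\Omega^j$.

Let $R$ be a quasiregular semiperfectoid $R_0$-algebra. For good $Y$, let
$\cG(Y)$ be the mod-$p$ cohomology $\widehat\Delta\{*\}$ of $Y\times\Spf R$, with
its Nygaard filtration and divided Frobenius maps. It is a complete filtered
module over $\cG=\cG(\mathrm{pt})$, natural in $R$. Its \emph{Hodge quotient}
$\cN^*\cG(Y)/\sigma$ is, up to a shift in each weight,
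\begin{equation}\label{quotient}
\bigoplus\nolimits_{a,b}\bH^a(\bar Y;U_b),\qquad U_b=L\Omega^b_{R/R_0}/p,
\end{equation}
where each $U_b$ is a bounded complex of $\F$-vector spaces. By completeness and
induction on the weight, a map of such modules is an equivalence if it is one on
Hodge quotients.

\begin{lem}\label{LHmixed}
Suppose that $Y$ is good, and that classes $e_\alpha\in H^{n_\alpha,w_\alpha}(Y)$
restrict to a Tate basis of $\bar Y$. Then they induce an equivalence
$\prod_\alpha\cG\{-w_\alpha\}[-n_\alpha]\simeq\cG(Y)$. For every quasisyntomic
ring $R$, $H^{*,*}(Y\times\Spf R)$ is the free $H^{*,*}(R)$-module on the
$e_\alpha$.
\end{lem}

\begin{proof}
Multiplication by $e_\alpha$ is a map $\cG\{-w_\alpha\}[-n_\alpha]\to\cG(Y)$
compatible with Frobenius. The product is the Nygaard completion of the direct
sum, by the finiteness condition on a Tate basis. Frobenius carries the Nygaard
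filtration to the adic filtration of the prism, for which these modules are
complete, so it is compatible with this completion. We thus obtain a map from
the product, and by \eqref{quotient} it is an equivalence on Hodge quotients.
Taking the fiber of $\varphi_w-1$ gives the last statement for quasiregular
semiperfectoid $R_0$-algebras. The general case follows by quasisyntomic descent
in $R$.
\end{proof}

\begin{thm}\label{mixed}
Let $i\ge1$. There are stable operations $\tilde\theta_m$ over $\Z_p$,
$m\in\Pi_i$, whose restrictions to $\F$ have the same Hodge classes as the
$\theta_m$. For every quasisyntomic ring $R$:
\begin{enumerate}
\item the stable operations on $H^{*,i}$ over $R$ form the free
$H^{*,*}(R)$-module on the $\cP^I\tilde\theta_m$;
\item if $n\ge2i$, the ring of all operations on $H^{n,i}$ over $R$ is
$H^{*,*}(R)\oo\cC_{n,i}$, with generators $\cP^I\tilde\theta_m$.
\end{enumerate}
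\end{thm}

\begin{proof}
The test objects of Example \ref{test}, and the classes $u$, $v$ and $z$, are
defined over $\Z_p$. By Lemma \ref{LHmixed}, $\cG$ of a test object is a product
of twists of $\cG$, indexed by monomials. Evaluating on a test class and
projecting to one monomial therefore gives a map
$\cG(\Z/p(i))\to\cG\{-w\}[-a]$, natural in $R$.

By Theorem \ref{stable}, the Hodge cohomology of $\nu(i)$ is finite-dimensional
in each degree and weight, and is detected by the corresponding functionals. So
we may choose finitely many of them in each degree and weight which form a basis
of the dual space. Together they give a map
\[
\cG(\Z/p(i))\to\prod\nolimits_\alpha\cG\{-w_\alpha\}[-a_\alpha].
\]
By \eqref{quotient} it is an equivalence on Hodge quotients, hence an
equivalence. Taking syntomic cohomology and descending to $R=\Z_p$, we find
stable operations over $\Z_p$ which are dual to the chosen functionals. Their
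Hodge classes over $\F$ are dual to them as well, so they form a basis of the
Hodge cohomology of $\nu(i)$. Suitable linear combinations are the
$\tilde\theta_m$.

The $E_\infty$-operations $\cP^I$ are defined over $\Z_p$ and commute with
restriction to $\F$. So the $\cP^I\tilde\theta_m$ restrict to a Tate basis of
$\nu(i)$, by Theorem \ref{stable}. If $n\ge2i$, then $n>i$, and the monomials in
the generators $\cP^I\tilde\theta_m$ restrict to a Tate basis of $K_{n-i}$, by
Theorem \ref{hodge}. Both statements now follow from Lemma \ref{LHmixed}.
\end{proof}

\section{Remaining cases}\label{sec:open}

Over a field of characteristic $p$, Theorem \ref{main} leaves no bidegree open.
In mixed characteristic we have not classified the unstable operations on
$H^{n,i}$ for $n<2i$. For $i<n<2i$ the classifying space is still good, and its
Hodge cohomology modulo $p$ is $\cC_{n,i}$. But Lemma \ref{log} depends on the
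vanishing of the operations $\cP^s$ with $s<0$, which we have proved only in
characteristic $p$. The problem is to decide which of the higher divided powers
in $\cC_{n,i}$ lift to $\Z_p$.

\end{document}
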